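\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
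\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The relative MMP up to dimension six]{The relative Minimal Model Program up to dimension six in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every step of the relative dlt MMP over a $\Q$-factorial variety of dimension at most six exists, in every characteristic $p>0$ and with no hypothesis on resolution of singularities. The program terminates in dimension four, and a program with scaling terminates in dimension five when the base is log canonical.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about a singularity is obtained by running a Minimal Model Program (MMP) over it. In positive characteristic two of the usual tools are missing: vanishing theorems fail, and resolutions are known to exist only up to dimension three.

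Flips for threefolds were constructed for $p>5$ in \cite{HX15,Bir16} and for $p=5$ in \cite{HW22b}. Hacon and Witaszek \cite[Theorem 1.1]{HW22a} showed that no restriction on $p$ is needed over a $\Q$-factorial threefold, provided that the exceptional locus lies in the reduced boundary. Koll\'ar \cite{Kol21} gave a version without $\Q$-factoriality, and mixed characteristic is treated in \cite{BMP23,TY23}. For fourfolds the same statement is proved in \cite[Theorem 1.1]{HW23} when $p>5$, assuming that the coefficients are standard or that log resolutions exist. Recent work such as \cite{Wal26} still uses it under hypotheses of this kind.

We remove these hypotheses in dimension four and go two dimensions further.

\begin{theorem}\label{thm:main}
Let $(Y,\Delta)$ be a $\Q$-factorial dlt pair of dimension $d$ over a perfect field of characteristic $p>0$. Let $\pi\colon Y\to X$ be a projective birational morphism onto a normal $\Q$-factorial variety, with $\Exc(\pi)\subseteq\lfloor\Delta\rfloor$.
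\begin{enumerate}
\item For every $d$, the cone theorem holds for $K_Y+\Delta$ over $X$, and every negative extremal ray can be contracted.
\item If $d\le 6$, then the flips exist as well. Hence a $(K_Y+\Delta)$-MMP over $X$ can be run with any choice of rays.
\item If $d\le4$, then every such MMP terminates with a minimal model. If $d=5$, then there is an MMP with scaling which terminates or whose scaling numbers tend to zero; it terminates if $(X,\pi_*\Delta)$ is log canonical.
\end{enumerate}
\end{theorem}

We do not assume that $(Y,\Delta)$ has a log resolution. One would like existence and termination for every $d$, and we fall short of this. We do not construct all the flips for $d\geq7$, and we do not prove termination for $d=6$, nor for $d=5$ over a base which is not log canonical.

As observed in \cite{HW22a}, every flipping curve of this MMP meets two components of $\lfloor\Delta\rfloor$. Part (2) therefore follows from the next result, in which the dimension is arbitrary.

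\begin{theorem}\label{thm:flips}
Let $f\colon Y\to Z$ be a flipping contraction for a $\Q$-factorial dlt pair $(Y,\Delta)$ of dimension $d$ over a perfect field of characteristic $p>0$. If every positive-dimensional fibre of $f$ meets at least $d-4$ components of $\lfloor\Delta\rfloor$, then the flip of $f$ exists.
\end{theorem}

The proofs in \cite{HW22a,HW23} show that the flipping contractions are relatively purely F-regular. We use no Frobenius splitting. Instead, a multiplicative filtration which is compatible with the Frobenius trace produces a valuation of bounded log discrepancy (Proposition \ref{prop:valuation}). Applied to filtrations by order of vanishing, and combined with the theorems of Keel \cite{Kee99} and Koll\'ar \cite{Kol12}, this gives semiampleness. Applied to the diagonal, it shows that the mobile part of the flipping algebra descends to a birational model. The second application needs a uniform lower bound for log discrepancies. The boundary components let us confine the valuations to a neighbourhood of a stratum of dimension at most four, and there the bound is needed only at non-closed points, where resolutions exist.

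\begin{corollary}\label{cor:pl}
Over a perfect field of characteristic $p>0$, pl-flips of $\Q$-factorial dlt fivefolds exist. So do flips of $\Q$-factorial dlt fivefolds over a curve whose flipping locus lies in a fibre contained in the reduced boundary.
\end{corollary}

\begin{corollary}\label{cor:factor}
In Theorem \ref{thm:main}, suppose that $d\le5$. Then finitely many steps of an MMP contract all the $\pi$-exceptional divisors which have positive log discrepancy for $(X,\pi_*\Delta)$. If $(X,\pi_*\Delta)$ is klt, then $\pi$ is a composition of flips and divisorial contractions.
\end{corollary}

Section 2 contains preliminaries. Section 3 develops the method of filtrations. Theorems \ref{thm:main} and \ref{thm:flips} are proved in Section 4, and the corollaries in Section 5.

\section{Preliminaries}

Throughout, $k$ is a perfect field of characteristic $p>0$ and $q=p^e$. Rings denoted by $R$ or $B$ are domains essentially of finite type over $k$. Boundaries have rational coefficients. Singularities of pairs are defined using all divisors over the variety; for dlt we use \cite[Definition 2.37]{KM98}. A \emph{flipping contraction} is a small projective birational morphism $f\colon Y\to Z$ of normal varieties such that $-(K_Y+\Delta)$ is $f$-ample and every divisor on $Y$ is $\Q$-linearly equivalent over $Z$ to a multiple of $K_Y+\Delta$. For a scheme projective over an affine base, nefness and ampleness are relative to that base.

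\subsection{Strata}
The \emph{strata} of a dlt pair $(Y,\Delta)$ are $Y$ and the log canonical centres.

\begin{lemma}\label{lem:strata}
Let $(Y,\Delta)$ be $\Q$-factorial and dlt.
\begin{enumerate}
\item For a stratum $V$ with normalisation $V^\nu$, the residue map gives $(K_Y+\Delta)|_{V^\nu}=K_{V^\nu}+\Delta_V$. The pair $(V^\nu,\Delta_V)$ is dlt, and its strata correspond to the strata contained in $V$.
\item A point lying on $l$ components of $\lfloor\Delta\rfloor$ lies on a stratum of codimension $l$ contained in all of them.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the easy direction of adjunction, applied repeatedly. It needs only resolution of excellent surfaces; see \cite[Lemma 4.8]{Kol13} and \cite[Section 2]{HW23}.

For (2), we claim that a component $E$ of $\lfloor\Delta\rfloor$ not containing $V$ meets $V^\nu$ in a union of components of $\lfloor\Delta_V\rfloor$. The intersection has pure codimension one, as $E$ is $\Q$-Cartier. The claim passes from a stratum to a stratum of codimension one in it, because a dlt surface is log smooth where two reduced boundary components meet. Now cut by the given components one at a time.
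\end{proof}

\subsection{Log discrepancies of real valuations}
Let $K/k$ be finitely generated of transcendence degree $n$. Unless stated otherwise, valuations are real and trivial on $k$. A valuation is \emph{on} a ring if it is nonnegative there. We regard $H^0(Y,D)$ as a subspace of $K$, write $v(M)$ for the least value of $v$ on a module $M$, and write $v(D)$ for the value of a local equation of a $\Q$-Cartier divisor $D$.

Fix a nonzero $\omega\in\Omega^n_K$ and put $K_Y=\dv\omega$ on every normal model $Y$. Define $T\colon K\to K$ so that the Cartier operator sends $f\omega$ to $T(f)\omega$. For a $p$-basis $x=(x_1,\dots,x_n)$ put $b_x=\omega/(\dlog x_1\wedge\dots\wedge\dlog x_n)$. The Cartier operator fixes logarithmic forms, so
\begin{equation}\label{eq:fixed}
T^e(f^qb_x^{q-1})=f.
\end{equation}
Set
\[
\ell(v)=\sup_x v(b_x),\qquad A_{Y,\Delta}(v)=\ell(v)-v(K_Y+\Delta).
\]
The second quantity does not depend on $\omega$. These definitions are modelled on Temkin's K\"ahler seminorm \cite{Tem16} and on Canton's log discrepancy \cite{Can20}. For a prime divisor $E$ we have $\ell(\ord_E)=1+\ord_E\omega$, so $A_{Y,\Delta}$ extends the usual log discrepancy. For divisorial $v$ and an integral Weil divisor $D$,
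\begin{equation}\label{eq:trace}
\begin{gathered}
v(T^ef)\geq \big(v(f)-(q-1)\ell(v)\big)/q,\\
T^eH^0(Y,qD+(1-q)K_Y)\subseteq H^0(Y,D).
\end{gathered}
\end{equation}

We shall use three elementary facts.
\begin{itemize}
\item[(a)] Let $w$ be a valuation of $K(t)$, with the form $\omega\wedge\dlog t$, or of a function field obtained from $K$ by a perfect extension of $k$. Then $\ell(w)\geq\ell(w|_K)$, because $p$-bases extend.
\item[(b)] Let $B$ be regular with $\Omega^n_B=B\omega$, and let $\fp\ne0$ be a prime. Choosing \'etale coordinates at $\fp$, we get a $p$-basis in $B$ with $x_1\in\fp$ and $b_x=x_1\cdots x_n/J$ for some $J\in B\setminus\fp$.
\item[(c)] Let $x$ be \'etale coordinates at the generic point of a subvariety $V=\{x_1=\dots=x_l=0\}$, and take $\omega=dx_1\wedge\dots\wedge dx_n/(x_1\cdots x_l)$. Then $T$ preserves the local ring at $V$ and its maximal ideal. On $k(V)$ it induces the operator attached to the residue of $\omega$. This is the basis of F-adjunction \cite{Sch09}.
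\end{itemize}

The next lemma replaces the usual retraction onto a log resolution.

\begin{lemma}\label{lem:density}
Let $w$ be a nontrivial valuation with $\ell(w)<\infty$ and with a centre on a variety $Y$. Given $f_1,\dots,f_s\in K^*$ and $\epsilon>0$, there is a divisorial valuation $w'$ with the same centre such that $|w'(f_i)-w(f_i)|<\epsilon$ and $\ell(w')<\ell(w)+\epsilon$. In particular, if $(Y,\Delta)$ is log canonical, then $A_{Y,\Delta}\geq0$ on all valuations centred on $Y$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is affine and that the $f_i$ include generators of $\cO(Y)$. Fix $\eta>0$, choose $x$ with $w(b_x)>\ell(w)-\eta$, and add $b_x$ to the $f_i$. Put $D_i=x_i\partial/\partial x_i$. Replacing $x_i$ by $f$ in the $p$-basis shows that $w(D_if)\geq w(f)-\eta$ for all $f$. The projections of $K$ onto the summands $x^\alpha K^p$ are polynomials of degree $n(p-1)$ in the $D_i$ over $\mathbb F_p$. By iteration, the projections onto the $x^\alpha K^q$ lower $w$ by at most $n(q-1)\eta$.

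Let $\iota\colon K\to K[[t_1,\dots,t_n]]$ be the Taylor homomorphism $x_i\mapsto x_i(1+t_i)$. For $|\gamma|<q$, the coefficient of $t^\gamma$ in $\iota$ is an $\mathbb F_p$-combination of these projections. So it lowers $w$ by at most $np\eta|\gamma|$. Fix a rational $\delta\in(np\eta,2np\eta)$, and for a valuation $v$ let $\tilde v$ be its Gauss extension with $\tilde v(t_i)=\delta$. Then $\iota(f)$ converges for $\tilde w$, and $\tilde w(\iota f-f)>w(f)$ for $f\neq0$.

Write $K=k(x)(y)$ with an irreducible relation $P(x,y)=0$, and write each $f_i$ as a quotient of polynomials $Q(x,y)$. For a truncation $y_1\in K[t]$ of $\iota(y)$, expand
\[
P(x(1+t),y_1+\zeta)=\sum P_j\zeta^j,\qquad Q(x(1+t),y_1+\zeta)=\sum Q_j\zeta^j.
\]
As the truncation grows, all the coefficients converge, with $P_0\to0$, $P_1\to\iota(\partial_yP)\neq0$ and $Q_0\to\iota(Q)$. So we can fix a large number $\mu$, and then a truncation, such that for $v=w$
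\begin{gather*}
\tilde v(P_j)+j\mu>\tilde v(P_1)+\mu\quad(j\ne1),\\
\tilde v(Q_0-Q)>v(Q),\qquad \tilde v(Q_j)+j\mu>v(Q)\quad(j\geq1).
\end{gather*}
These are open conditions on finitely many values of $v$. They therefore hold for some $\Q$-valued divisorial $v$ with the same centre as $w$ and with $|v(f_i)-w(f_i)|<\eta$. To find $v$, pass to a regular alteration \cite{dJ96} on which the functions involved have normal crossings, and take a monomial valuation at the centre of an extension of $w$.

Hensel's lemma gives a root $\zeta$ with $\tilde v(\zeta)>\mu$ in the $\tilde v$-completion of $K(t)$. It defines an embedding $\iota'$ of $K$ in this completion, with $\iota'(x_i)=x_i(1+t_i)$ and $\tilde v(\iota'f_i-f_i)>v(f_i)$. Thus $w'=\tilde v\circ\iota'$ has the same centre as $v$ and the same values on the $f_i$. It is the restriction of a divisorial valuation of $K(t,\zeta)$, so it is divisorial.

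The derivations $t_i\partial/\partial t_i$ do not lower $\tilde v$. For any $p$-basis $x'$, evaluating $\iota'(\dlog x'_1\wedge\dots\wedge\dlog x'_n)$ on them gives $w'(b_x/b_{x'})+n\delta\geq0$. Hence $\ell(w')\le w'(b_x)+n\delta<\ell(w)+\eta+n\delta$. Take $\eta$ small.
\end{proof}

\subsection{Orders of vanishing}
We write $\ord_z$ for the $\fm_z$-adic order at a point $z$. By \emph{Izumi's inequality} \cite{Ree89}, a divisorial valuation $v$ on the local ring of a normal variety at $z$ satisfies $v\le\kappa\ord_z$ on that ring, for some constant $\kappa$. If the centre of $v$ is not $z$, one first bounds $v$ by the order at a point above $z$ of the corresponding divisor on a regular alteration.

By \emph{Fujita vanishing} \cite[Theorem 1.5]{Kee03} and Castelnuovo--Mumford regularity, every ample divisor has a multiple $H$ such that $H+N$ is base point free for all nef Cartier divisors $N$.

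\begin{lemma}\label{lem:curve}
Let $k$ be algebraically closed. Let $W$ be normal and integral of dimension $n\geq2$, and projective over the local ring of a variety at a closed point. For closed points $z,z'$ of a complete curve $C\subseteq W$, there is a constant $\kappa$ such that every effective Cartier divisor $G$ satisfies
\[
G\cdot C\geq\mult_zC\cdot\ord_zG-\kappa\ord_{z'}G.
\]
\end{lemma}

\begin{proof}
Blow up $z$, with exceptional divisor $E$, and let $C_1$ be the strict transform of $C$. Choose a regular projective alteration of the blow-up carrying a prime divisor $P$ which maps onto $C_1$, and an ample divisor $H$ on it. The pullback $G'$ of $G-\ord_z(G)E$ is effective, so $(G'-\ord_P(G)P)\cdot P\cdot H^{n-2}\geq0$. The cycle $P\cdot H^{n-2}$ pushes forward to a positive multiple of $C_1$. Now apply Izumi's inequality at $z'$ to $\ord_P$.
\end{proof}

\subsection{A criterion for semiampleness}

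\begin{lemma}\label{lem:keel}
Let $k$ be algebraically closed and let $L$ be a nef line bundle on a projective $k$-scheme $Z$. Put $\V=\Spec_Z\bigoplus_{m\geq0}L^m$, and write $\V_V$ for its part over $V\subseteq Z$. Assume that
\begin{enumerate}
\item there is a closed set-theoretic equivalence relation $\cE\subseteq\V\times\V$, proper over $\V$, such that every complete curve in $\V$ lies in one class;
\item if $V$ is a subvariety of positive dimension and $L|_V$ is not big, then $\V_V$ is covered by complete curves.
\end{enumerate}
Then $L$ is semiample.
\end{lemma}

\begin{proof}
The bundle $L$ is semiample if and only if $\V$ has a proper morphism to an affine scheme. Indeed, such a morphism contracts no fibre of $\V\to Z$, so at each point of $Z$ some section of a positive power of $L$ does not vanish. The converse is clear.

The assumptions pass to closed subsets. By Noetherian induction and \cite[Theorem 0.2]{Kee99}, we may assume that $Z$ is reduced, that its components have positive dimension, that $L$ is big on none of them, and that $L$ is semiample on an ample divisor $Z'\subsetneq Z$. By (2), every class meets $\V_{Z'}$.

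Let $\V_{Z'}\to Q'$ be a proper surjection with connected fibres onto an affine scheme. Its fibres lie in classes. So $\cE$ induces an equivalence relation on $Q'$ which is proper, hence finite. By \cite[Theorem 6]{Kol12} it has a geometric quotient $Q$, which is affine because $Q'\to Q$ is finite and surjective. The image $\Gamma\subseteq\V\times Q$ of $\cE\cap(\V\times\V_{Z'})$ is proper over $Q$, and it is proper and bijective over $\V$. Thus $\Gamma\to\V$ is a finite universal homeomorphism, and a power of the Frobenius of $\V$ factors through it. This gives a proper morphism $\V\to Q$.
\end{proof}

\section{Traces and filtrations}

\subsection{From filtrations to valuations}
Let $S=\bigoplus_{j\geq0}S_ju^j\subseteq K[u]$ be a graded $k$-algebra. We assume that $S[1/c_0]=B[u^{\pm1}]$ for some homogeneous $c_0\in S$ and some $B$ with fraction field $K$. For a valuation $w$ of $K$ put
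\[
\sigma(w)=\inf\{w(f)/j\mid j>0,\ f\in S_j\}.
\]
When this is finite and $\beta\geq0$, put $w_\beta(fu^j)=w(f)-j\sigma(w)+j\beta$. Thus $w_\beta(y)\geq\beta\deg y$ for homogeneous $y\in S$.

\begin{definition}
A \emph{trace} $\Theta$ on $S$ is a sequence of maps
\[
\Theta_e(fu^{qj})=T^e(g_ef)\,u^{j+1},
\]
extended by zero in degrees not divisible by $q$, such that $\Theta_e(S)\subseteq S$ for $e\gg0$. Here $g_e\in K^*$, and we require that $g_e/g^{\lfloor q/r\rfloor}$ takes finitely many values for some $g\in K^*$ and $r\geq1$. We set
\[
A_\Theta(w)=\ell(w)+\sigma(w)-w(g)/r .
\]
A \emph{filtration} is a decreasing family $(\cF^\lambda)_{\lambda\in\R}$ of graded ideals with $\cF^0=S$ and $\cF^\lambda\cF^\mu\subseteq\cF^{\lambda+\mu}$. It has \emph{loss} $\alpha$ for $\Theta$ if, for $e\gg0$, we have $\Theta_e(\cF^{q\lambda})\subseteq\cF^{\lambda-\alpha}$ for all $\lambda$. A function \emph{dominates} $\cF$ if it is at least $\lambda$ on the homogeneous elements of $\cF^\lambda$.
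\end{definition}

The \emph{join} of filtrations $\cF_1,\dots,\cF_l$ has $\lambda$-th term $\sum_{\lambda_1+\dots+\lambda_l=\lambda}\bigcap_i\cF_i^{\lambda_i}$ (cf.\ \cite{XZ21}). It is a filtration containing each $\cF_i$, and losses add. Its $\lambda$-th term lies in $\sum_i\cF_i^{\lambda/l}$.

For an ideal $\fm$ with $N$ generators, and with real exponents rounded up, we have
\begin{equation}\label{eq:skoda}
\fm^{q\lambda}\subseteq(\fm^{\lambda-N})^{[q]}.
\end{equation}
So a $p^{-e}$-linear endomorphism of the ring sends $\fm^{q\lambda}$ into $\fm^{\lambda-N}$.

\begin{example}\label{ex:trace}
Let $Y\to\Spec R$ be projective and birational with $Y$ normal. Let $D$ be Cartier, $\Delta\geq0$, and $S_j=H^0(Y,jD)$. Take a nonzero $g\in H^0(Y,r(D-K_Y-\Delta))$. For a suitable nonzero $h\in R$, the element $g_e=hg^{\lfloor q/r\rfloor}$ lies in $H^0(Y,qD-(q-1)(K_Y+\Delta))$ for all $e$. By \eqref{eq:trace} it defines a trace.
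\end{example}

For a filtration $\cF$ and homogeneous $y\in S$ put
\[
\rho(y)=\sup\{\lambda\mid y^\nu\in\cF^{\nu\lambda}\text{ for some }\nu\geq1\}.
\]

\begin{proposition}\label{prop:valuation}
Suppose that $\cF$ has loss $\alpha_\Theta$ for each $\Theta$ in a nonempty set of traces. After replacing $c_0$ by a nonzero multiple, the following holds. For every homogeneous multiple $y_0$ of $c_0$ with $\rho(y_0)<\infty$, there are a valuation $w$ of $K$ and $\beta\geq0$ such that $w_\beta$ dominates $\cF$ and
\[
w_\beta(y_0)=\rho(y_0),\qquad A_\Theta(w)\le\alpha_\Theta+\beta\quad\text{for all }\Theta.
\]
If $S=R[u]$ and $\cF$ is extended from $R$, then $\beta=0$.
\end{proposition}

\begin{proof}
We arrange that $B$ is regular, that $\Omega^n_B=B\omega$, and that for one of the traces $g$ and all the $g_e$ are units in $B$. On homogeneous elements we have
\begin{equation}\label{eq:seminorm}
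\begin{gathered}
\rho(y^\nu)=\nu\rho(y),\qquad \rho(yy')\geq\rho(y)+\rho(y'),\\
\rho(y+y')\geq\min\{\rho(y),\rho(y')\}\quad\text{if }\deg y=\deg y'.
\end{gathered}
\end{equation}

Fix a trace $\Theta$ and a $p$-basis $x$. Write $q=r\nu+i$ with $1\le i\le r$. The elements $h_e=b_x^{i-1}g^\nu/(g_eu^i)$ form a finite set. Call a homogeneous $s\in S$ \emph{admissible} if $y_s=(sb_x/u)^r/g$ and all the $sh_e$ lie in $S$. Nonzero admissible elements exist, and their homogeneous multiples are admissible. By \eqref{eq:fixed},
\[
\Theta_e(y_s^\nu s^ih_e)=s .
\]
If $r\lambda<\rho(y_s)$, then $y_s^\nu\in\cF^{q\lambda}$ for $e\gg0$, so $s\in\cF^{\lambda-\alpha_\Theta}$. Therefore
\begin{equation}\label{eq:key}
\rho(y_s)\le\rho(s^r)+r\alpha_\Theta\qquad\text{for all }\Theta,\ x\text{ and admissible }s.
\end{equation}

We now follow Berkovich's proof that the spectrum is nonempty \cite[Theorem 1.2.1]{Ber90}. If a function $\rho'$ satisfies \eqref{eq:seminorm} and \eqref{eq:key}, and $\rho'(z)<\infty$, then the increasing limit
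\[
\rho'_z(y)=\lim_{\nu\to\infty}\big(\rho'(z^\nu y)-\nu\rho'(z)\big)\geq\rho'(y)
\]
satisfies them too; for \eqref{eq:key}, use the admissible elements $sz^\nu$. Consider the functions $\rho'\geq\rho$ which satisfy \eqref{eq:seminorm}, \eqref{eq:key}, $\rho'(1)=0$ and $\rho'(y_0y)=\rho(y_0)+\rho'(y)$ for all $y$. This set contains $\rho_{y_0}$. It is closed under suprema of chains and under $\rho'\mapsto\rho'_z$. A maximal element $\rho'$ has $\rho'_z=\rho'$ whenever $\rho'(z)<\infty$, so it takes products to sums. It is finite on $c_0$, and so it defines a semivaluation $w$ of $B$ and a real number $\rho'(u)$.

Suppose that $\fp=\{w=\infty\}$ is nonzero. Choose $x$ and $J$ as in (b), and take the trace singled out at the start. For $N\gg0$ the element $s=J^rc_0^N$ is admissible, with $\rho'(s)<\infty$ and $\rho'(y_s)=\infty$. This contradicts \eqref{eq:key}. Hence $w$ is a valuation of $K$.

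As $\rho'\geq0$, we have $\rho'=w_\beta$ with $\beta=\rho'(u)+\sigma(w)\geq0$. Now \eqref{eq:key} reads $w(b_x)-\rho'(u)-w(g)/r\le\alpha_\Theta$. Taking the supremum over $x$ gives the required inequality.

For the last assertion, write $y_0=fu^j$. Then $j>0$, and $w(f)+j\beta=\rho(f)\le w(f)$.
\end{proof}

\subsection{Semiampleness}

\begin{theorem}\label{thm:semiample}
Let $Y\to\Spec R$ be projective and birational, with $Y$ and $R$ normal. Let $F\geq0$ be a Cartier divisor with $-F$ ample, and let $L$ be a nef Cartier divisor. Suppose that $\bigoplus_mH^0(Y,mL)u^m$ has a finite set of traces such that, for some $\epsilon>0$,
\[
\max_\Theta A_\Theta(v)\geq\epsilon\,v(F)\qquad\text{for all valuations $v$ on }R.
\]
Then $L$ is semiample.
\end{theorem}

\begin{proof}
By \cite[Theorem 1.1]{CT20} it suffices to treat each geometric fibre. The hypothesis survives localisation and, by (a), extension of $k$ to an algebraically closed field. So we assume that $k$ is algebraically closed and that $R$ is the local ring of a variety at a closed point, and we consider the closed fibre $Y_0$. Replacing $F$ by a multiple, we assume that $H=-F$ is such that $H+N$ is free for every nef Cartier divisor $N$. In particular $\sigma(v)=-v(L)$.

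Let $W=\mathbb P_Y(\cO(L)\oplus\cO(2L))$, with its nef tautological divisor $\Xi$. Then $H+\Xi$ is ample, and
\[
S_j:=H^0(W,j\Xi)=\bigoplus_{m=j}^{2j}H^0(Y,mL)t^m\subseteq K(t).
\]
The sections $\Sigma_0$ and $\Sigma_\infty$ of $W\to Y$ given by $t=0,\infty$ satisfy $\Xi\sim L+\Sigma_\infty\sim2L+\Sigma_0$. Put $W^\circ=W\setminus(\Sigma_0\cup\Sigma_\infty)$. These relations show that a complete curve in $W^\circ$ is $\Xi$-trivial. They also show that a connected complete $\Xi$-trivial curve lies in $W^\circ$, in $\Sigma_0$ or in $\Sigma_\infty$.

\smallskip
\emph{Step 1: traces on $S=\bigoplus S_ju^j$.} We use the form $\omega\wedge\dlog t$. Fix an integer $r'\geq2/\epsilon$, nonzero generators $y$ of $H^0(Y,r'L)$, and a nonzero $h'\in\bigcap_{0\le i<r'}H^0(Y,iL)$. Each given trace $(g_e)$ yields the traces $(g_et^q)$ and $(g_eh'y^{\lfloor q/r'\rfloor}t^{2q})$ on $S$. For $S$ we have $\sigma(w)=\min_{i=1,2}i\,(w(t)-w(L))$, and some $y$ has $w(y)\le w(F)-r'w(L)$. By (a), the new traces satisfy
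\begin{equation}\label{eq:slackW}
\max A_\Theta(w)\geq\tfrac\epsilon2\,w(F).
\end{equation}

There is $\alpha>0$ such that, for every closed point $z\in W^\circ$, the filtration of $S$ by order of vanishing at $z$ has loss $\alpha$ for these traces. Indeed, by \eqref{eq:trace} there is a nonzero $h\in R$ such that every $h\Theta_e$ maps $\cO(qj\Xi)$ to $\cO((j+1)\Xi)$ on $W^\circ$. We apply \eqref{eq:skoda}, and then remove $h$ by the uniform Artin--Rees theorem \cite{DO89}. Fix an integer $\lambda_0\geq12\alpha/\epsilon+1$.

\smallskip
\emph{Step 2: the sets $B_z$.} Let $\Lambda$ bound the length of $\cO_{W,z}/\fm_z^{\lambda_0}$ for all closed $z\in W^\circ$, and put $M=2\Lambda+2$. Consider the images in $\cO(H)\otimes\cO_{W,z}/\fm_z^{\lambda_0}$ of
\[
\bigoplus_{|m-\Lambda-1|\le i}H^0(Y,H+mL)t^m,\qquad 0\le i\le\Lambda+1 .
\]
Two consecutive images coincide. So for some $0\le m_1<m_2\le M$, the polynomials $\sum_{m=m_1}^{m_2}f_mt^m$ vanishing to order $\lambda_0$ at $z$ can have arbitrary $f_{m_1}$ and $f_{m_2}$. Multiply them by the free system $\bigoplus_{m=M-m_1}^{2M-m_2}H^0(Y,H+mL)t^m$. We find that the sections of $2H+M\Xi$ vanishing to order $\lambda_0$ at $z$ have their base locus in $W^\circ$. This locus lies in the closed fibre, since any section can be multiplied by $\fm_R^{\lambda_0}$.

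Let $B_z$ be the connected component of the base locus through $z$, and let $\fb_z\subseteq\fm_z^{\lambda_0}$ be the part of the base ideal supported on $B_z$. On the blow-up of $\fb_z$, with exceptional divisor $E$, the divisor $2H+M\Xi-E$ is globally generated near $E$. Hence it is nef, and adding $H+\Xi$ makes it ample. So
\begin{equation}\label{eq:gg}
\fb_z^\nu\otimes\cO\big(\nu(3H+(M+1)\Xi)\big)\text{ is globally generated for }\nu\gg0 .
\end{equation}

\smallskip
\emph{Step 3: separating points.} Put $\beta_0=(M+1+6/\epsilon)^{-1}$. We claim that if $B_z\cap B_{z'}=\emptyset$, then for every $\eta>0$ there are $j>0$ and $G\in|j\Xi|$ with
\begin{equation}\label{eq:separate}
\ord_zG\geq\beta_0j/3,\qquad\ord_{z'}G\le\eta j .
\end{equation}
Apply Proposition \ref{prop:valuation} to the join of the filtrations at $z$ and $z'$, which has loss $2\alpha$. Let $(w,\beta)$ be any pair which it produces. The centre of $w$ on $W$ lies outside $B_z$ or outside $B_{z'}$, so \eqref{eq:gg} gives $3w(F)+(M+1)\beta\geq\lambda_0$. By \eqref{eq:slackW}, $\frac\epsilon2w(F)\le2\alpha+\beta$. Hence $\beta\geq\beta_0$. Consequently $\rho(y_0)\geq\beta_0\deg y_0$ for all homogeneous multiples $y_0$ of $c_0$.

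Take for $y_0$ the product of $c_0$ with a section of $H+i\Xi$ which does not vanish at $z'$, viewed in $S_i$. Then $\ord_{z'}y_0^\nu\le\kappa\nu$ with $\kappa$ independent of $i$. For $\nu\gg0$ and $j=\nu\deg y_0$ we can write $y_0^\nu=G+G'$, where $\ord_zG$ and $\ord_{z'}G'$ are at least $\beta_0j/3$. For $i\gg0$, the section $G$ satisfies \eqref{eq:separate}.

\smallskip
\emph{Step 4: conclusion.} Call two closed points of $W^\circ$ equivalent if they are joined by a chain of complete curves in $W^\circ$. For equivalent points $z,z'$, Lemma \ref{lem:curve} applied along the chain gives $\ord_zG\le\kappa\ord_{z'}G$ for all $j$ and all $G\in|j\Xi|$. By Step 3, the points $z$ and $z'$ are therefore equivalent if and only if $B_z\cap B_{z'}\neq\emptyset$.

The $B_z$ form a bounded family of connected projective sets. So equivalent points are joined by connected $\Xi$-trivial curves of degree at most some $d_0$. The pairs of points of $W$ which are equal or joined by such a curve form a closed set, by properness of Chow varieties. Restrict this set to the closed fibre $\V$ of $W\setminus\Sigma_\infty$, and declare the zero section to be one class. We obtain a relation as in Lemma \ref{lem:keel}(1).

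Let $C$ be a complete curve through $z\in W^\circ$ with $\Xi\cdot C>0$. The class of $z$ is a complete subset of $W^\circ$, so it misses some $z'\in C\cap W^\circ$. By \eqref{eq:separate} and Lemma \ref{lem:curve}, $\Xi\cdot C\geq\frac{\beta_0}3\mult_zC$.

Now let $V\subseteq Y_0$ be a subvariety of dimension $i>0$, with preimage $W_V$. Suppose that $z\in W_V\cap W^\circ$ lies on no complete curve in $W_V\cap W^\circ$. Then the Seshadri constant of $\Xi|_{W_V}$ at $z$ is at least $\beta_0/3$, and so
\begin{equation}\label{eq:volume}
(2^{i+1}-1)\,L^i\cdot V=\Xi^{i+1}\cdot W_V\geq(\beta_0/3)^{i+1}\mult_zW_V .
\end{equation}
Thus $L|_V$ is big. This proves condition (2) of Lemma \ref{lem:keel}, and the theorem follows.
\end{proof}

\begin{remark}\label{rem:seshadri}
Suppose that the traces come from Example \ref{ex:trace} on $Y$ itself. Then we can take $h=1$ in Step 1. So $\beta_0$ depends only on $Y$, $F$ and $\epsilon$, and not on $L$ or on the closed fibre. If moreover $k$ is algebraically closed and $L$ is ample, then $W^\circ$ contains no complete curve. By \eqref{eq:volume} with $i=1$, the Seshadri constant of $L$ is then at least $\beta_0^2/27$ at every closed point.
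\end{remark}

\subsection{Finitely many asymptotic orders}
Let $R$ have fraction field $K$. Let $\cR=\bigoplus\cR_mu^m$ be a graded algebra of nonzero fractional ideals with $\cR_0=R$, which becomes $R[1/c][u]$ after inverting some $c\in R\setminus\{0\}$. Fix a nonempty set of traces on $\cR$.

\begin{lemma}\label{lem:rate}
We can choose $c$ so that $v(\cR_m)\le m\sigma(v)+v(c)$ for all $m\geq1$ and all valuations $v$ on $R$.
\end{lemma}

\begin{proof}
Take a trace and a $p$-basis $x$ in $R$, and write $dx_1\wedge\dots\wedge dx_n=J\omega$. For $f\in\cR_{qm}$,
\[
g_ef/J=\sum_{0\le\gamma_i<q}x^\gamma\big(J^{-1}T^e(g_ex^{q-1-\gamma}f)\big)^q .
\]
The traces on the right lie in $\cR_{m+1}$. Letting $e\to\infty$ gives $v(\cR_{m+1})\le m\sigma(v)+v(g)/r+v(J)$. The case $m=1$ bounds $\sigma(v)$ from below, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:finite}
Let $c$ be as in Lemma \ref{lem:rate}, and let $\cG$ be a filtration of $\cR$ with losses $\alpha_\Theta$. Assume that $w(c)$ is bounded on the set of pairs $(w,\beta)$ such that $0\le\beta\le1$, $w_\beta$ dominates $\cG$, and $A_\Theta(w)\le\alpha_\Theta+n+2$ for all $\Theta$.

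Then there is a finite set $\Sigma\subseteq K^*\otimes\Q$ with the following property. If $v$ is a valuation on $R$ and a positive multiple of $v_0$ dominates $\cG$, then $\sigma(v)=v(b)$ for some $b\in\Sigma$.
\end{proposition}

The filtration with $\cG^\lambda=0$ for $\lambda>0$ is allowed, and it imposes no condition on $v$.

\begin{proof}
Fix an integer $\lambda_0\geq1$ such that $w(c)\le\lambda_0-1$ on the given set. Let $\cJ_1$ be the kernel of the map $K[u]\otimes_kK\to K$ given by multiplication and $u\mapsto1$. Let $\Lambda$ be the length of the quotient by $\cJ_1^{\lambda_0}$. Fix finitely many generators of each of $\cR_1,\dots,\cR_{\Lambda+1}$. For each choice of one generator $f_m$ in every degree, fix a nontrivial relation
\begin{equation}\label{eq:relation}
\sum_{m=1}^{\Lambda+1}f_mu^m\otimes b_m\in\cJ_1^{\lambda_0},\qquad b_m\in K.
\end{equation}
Let $\Sigma$ consist of the elements $(b_{m'}/b_m)^{1/(m-m')}$ with $m\ne m'$ and $b_mb_{m'}\neq0$, over all these relations. Suppose that $v$ is as in the statement and $\sigma(v)\notin v(\Sigma)$.

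Extend $v$ to an algebraically closed field $\LL$ with value group $\R$ and valuation ring $\cO_\LL$. Choose $\theta\in\LL$ with $v(\theta)=-\sigma(v)$. Let $\cJ$ be the kernel of the evaluation $K[u]\otimes_k\LL\to\LL$, $u\mapsto\theta$. It is a maximal ideal, locally generated by $n+1$ elements. Each relation \eqref{eq:relation} gives $\sum f_mu^m\otimes b_m\theta^{-m}\in\cJ^{\lambda_0}$. Its nonzero coefficients $b_m\theta^{-m}$ have distinct values. Choose $\gamma>0$ so that, in each relation, these values differ by at least $\gamma\lambda_0$.

On the ring $\cR\otimes_k\cO_\LL$ take the join of the two families of ideals
\[
\cJ^\lambda\cap(\cR\otimes\cO_\LL)\qquad\text{and}\qquad\cR\otimes\{a\in\cO_\LL\mid v(a)\geq\gamma\lambda\}.
\]
Let $\cD^\lambda\subseteq\cR$ be spanned by the homogeneous $y$ for which $y\otimes1$ lies in the $\lambda$-th term of this join. The filtration $\cD$ has three properties.
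\begin{itemize}
\item It has loss $n+1$ for every trace. To see this, extend $\Theta_e$ by taking $q$-th roots on $\LL$, and use \eqref{eq:skoda}.
\item It is dominated by $v_0/\gamma$, as we see by evaluating at $u=\theta$.
\item For every choice of the $f_m$, some $f_mu^m$ lies in $\cD^{\lambda_0}$. To see this, divide the relation by its coefficient of least value.
\end{itemize}

Let $\cF$ be the join of $\cD$ and $\cG$. It is dominated by a multiple of $v_0$. Let $(w,\beta)$ be produced from $\cF$ by Proposition \ref{prop:valuation}, and suppose that $\beta\le1$. Then $w(c)\le\lambda_0-1$. Choose the $f_m$ with $w(f_m)=w(\cR_m)$. The third property and Lemma \ref{lem:rate} give $\lambda_0\le w(c)+(\Lambda+1)\beta$. So in every case $\beta\geq1/(\Lambda+1)$, and therefore
\[
\rho(c_0fu^m)\geq m/(\Lambda+1)\qquad\text{for all }f\in\cR_m .
\]
But if $v(f)=v(\cR_m)$, then $v_0(c_0fu^m)\le v_0(c_0)+v(c)$ for all $m$. This contradicts the domination of $\cF$ by a multiple of $v_0$.
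\end{proof}

\section{The proof of Theorem \ref{thm:main}}

\subsection{The cone theorem and contractions}
Let $(Y,\Delta)\to X$ be as in Theorem \ref{thm:main}. Since $X$ is $\Q$-factorial, there is an effective exceptional Cartier divisor $F$ with $-F$ ample over $X$. For a small rational $\epsilon>0$, the divisor $\Delta'=\Delta-\epsilon F$ is effective. By Lemma \ref{lem:density},
\[
A_{Y,\Delta'}(v)\geq\epsilon\,v(F).
\]
Let $L$ be a nef Cartier divisor with $L-K_Y-\Delta'$ ample over $X$. Over an affine open subset of $X$, generating sections of a multiple of $L-K_Y-\Delta'$ give traces as in Example \ref{ex:trace}, with $\max A_\Theta=A_{Y,\Delta'}$. So Theorem \ref{thm:semiample} and Remark \ref{rem:seshadri} apply to $L$.

The use of Frobenius jets in the next lemma comes from \cite{MS14}.

\begin{lemma}\label{lem:nef}
There is an integer $C>0$ with the following property. Let $L$ and $D$ be Cartier divisors such that $L$, $L-K_Y-\Delta'$, and $iD-K_Y-\Delta'-CL$ for $i=1,2$ are ample over $X$. Then $D$ is nef over $X$.
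\end{lemma}

\begin{proof}
We may assume that $X$ is affine and $k$ is algebraically closed. Let $N$ bound the embedding dimensions of $Y$. By Remark \ref{rem:seshadri}, we can choose $C$, independently of $L$, so that all Seshadri constants of $CL$ exceed $N$.

Fix a closed point $y$ with local ring $(B,\fm)$, and move $D$ off $y$. By Serre vanishing on the blow-up of $y$, the sections of $qCL$ surject onto the jets modulo $\fm^{qN}\subseteq\fm^{[q]}$ for $q\gg0$.

Let $g$ be a local equation at $y$ of a Cartier multiple $r(K_Y+\Delta')$. Put $\nu=\lfloor q/r\rfloor$, and choose $h\ne0$ lying in $H^0(Y,(r\nu+1-q)K_Y)$ for all $q$. Let $\fb_j=H^0(Y,jD)B$. We claim that, for $q\gg0$ and all $j\geq0$,
\begin{equation}\label{eq:saturated}
T^e(hg^\nu\fb_j)\subseteq\fb_{j'},\qquad\text{where }j'=\lceil j/q\rceil+1.
\end{equation}
Put $P=(qj'-j)D-r\nu(K_Y+\Delta')$. Since $q\le qj'-j<2q$, Fujita vanishing shows that $P-qCL$ is free for $q\gg0$. So $H^0(Y,P)$ surjects onto the jets modulo $\fm^{[q]}$. By Nakayama's lemma it generates $\cO(P)_y=g^\nu B$ over $B^q$. Moreover $T^e$ maps $h\,H^0(Y,P)\,H^0(Y,jD)$ into $H^0(Y,j'D)$, by \eqref{eq:trace}. This proves \eqref{eq:saturated}.

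Thus the filtration $\sum_{j\geq\lambda}\fb_j$ of $B[u]$ has loss $-1$ for the trace $(hg^\nu)$, which has $A_\Theta=A_{Y,\Delta'}\geq0$. By Proposition \ref{prop:valuation}, some nonzero element of $B$ has $\rho=\infty$. Hence there are $G\in|jD|$ with $\ord_y(G)/j$ arbitrarily small. By Lemma \ref{lem:curve}, $D$ is nonnegative on every complete curve through $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $D_0=m_0(K_Y+\Delta')$ be Cartier, and suppose that it is not nef over $X$. For an ample Cartier divisor $H$, let $\tau$ be the largest number such that $H+\tau D_0$ is nef. We claim that $\tau$ is rational with denominator at most $1/\delta$, where $\delta=1/((C+2)m_0)$.

Otherwise there are positive integers $a,b,a',b'$ with
\[
0<a\tau-b<\delta,\qquad 0<b'-a'\tau<\delta,\qquad b'>Cb+1 .
\]
Then $L=aH+bD_0$ and $D=a'H+b'D_0$ satisfy the assumptions of Lemma \ref{lem:nef}, although $D$ is not nef. This proves the claim.

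The cone theorem for $K_Y+\Delta'$ now follows from \cite[Theorem 3.15]{KM98}. Letting $\epsilon\to0$ gives it for $K_Y+\Delta$.

A $(K_Y+\Delta)$-negative extremal ray is $(K_Y+\Delta')$-negative for small $\epsilon$. It has a supporting nef Cartier divisor $L$ with $L-K_Y-\Delta'$ ample. By Theorem \ref{thm:semiample}, $L$ defines a contraction $f\colon Y\to Z$ over $X$. If a Cartier divisor $N$ is zero on the ray, then $N+mL$ is another such supporting divisor for $m\gg0$. Hence $N\sim_{\Q,Z}0$. In particular, if $f$ is small, then it is a flipping contraction.
\end{proof}

\subsection{Flips}
We need two more lemmas. The first is a form of inversion of adjunction for real valuations.

\begin{lemma}\label{lem:inversion}
Let $(Y,\Delta)$ be $\Q$-factorial and dlt, with $\lfloor\Delta\rfloor=E_1+\dots+E_l$. Let $\fq\in Y$ be a point of codimension at most $l+3$ lying on all the $E_i$. Put $\Delta_-=\Delta-\eta\sum E_i$, where $0<\eta<1$. Then $A_{Y,\Delta_-}(w)>0$ for every nontrivial valuation $w$ on $B=\cO_{Y,\fq}$.
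\end{lemma}

\begin{proof}
By Lemma \ref{lem:strata}, $\fq$ lies on a stratum $V$ of codimension $l$, and $(V^\nu,\Delta_V)$ is klt. The ring $\bar B=\cO_{V,\fq}$ has dimension at most three. Choose $c\in B$, nonzero on $V$, such that $B[1/c]$ is regular and $\Delta=\sum E_i$ there. A log resolution of $(V^\nu,\Delta_V+\dv c)$ exists over a neighbourhood of $\fq$ \cite{CP19,CJS20}. So $(V^\nu,\Delta_V+\epsilon\dv c)$ is log canonical there for some $\epsilon>0$. We claim that
\begin{equation}\label{eq:inversion}
A_{Y,\Delta}(w)\geq\epsilon\,w(c).
\end{equation}

By Lemma \ref{lem:density} we may assume that $w$ is divisorial. Choose $\omega$ as in (c), and let $g$ be a local equation of $r(K_Y+\Delta)$ at $\fq$. There is $h\in B$, nonzero on $V$, such that $g_e=hg^{\lfloor q/r\rfloor}$ is a section of $(1-q)(K_Y+\Delta)$ over $B$ for all $e$. The maps $T^e(g_e\,\cdot)$ preserve $B$. By (c) they induce a trace $\Theta$ on $\bar B[u]$ with $A_\Theta=A_{V^\nu,\Delta_V}$.

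Let $\cF^\lambda$ be the image in $\bar B$ of $\{f\in B\mid w(f)\geq\lambda\}$. By \eqref{eq:trace}, $\cF$ has loss $A_{Y,\Delta}(w)$. By Izumi's inequality, $\cF^\lambda\subseteq\fm_{\bar B}^{\lambda/\kappa}$, so $\rho$ is finite on nonzero elements. Proposition \ref{prop:valuation} gives a valuation $v$ on $\bar B$ with $v(c)\geq w(c)$ and $A_{V^\nu,\Delta_V}(v)\le A_{Y,\Delta}(w)$. By Lemma \ref{lem:density}, $A_{V^\nu,\Delta_V}(v)\geq\epsilon\,v(c)$. This proves \eqref{eq:inversion}.

If $A_{Y,\Delta_-}(w)\le0$, then \eqref{eq:inversion} gives $w(c)=0$ and $w(E_i)=0$ for all $i$. So $w$ is centred at a regular point outside $\Supp\Delta$. There (b) gives $A_{Y,\Delta_-}(w)>0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $R$ be the local ring of a normal variety at a closed point $z$. Let $I\neq0$ be a proper ideal and $U=\Spec R\setminus V(I)$. Let $Y'\to\Spec R$ be a normal projective birational model, and let $L$ be a nef Cartier divisor on $Y'$ which over $U$ is the pullback of a Cartier divisor on $U$. Then there are a normalised blow-up $Y''$ of an ideal containing a power of $I$, and a $\Q$-Cartier divisor on $Y''$, which has the same pullback as $L$ to a common model.
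\end{lemma}

\begin{proof}
Call such normalised blow-ups \emph{admissible}. Choose an admissible $Y_1$ on which $I$ becomes invertible and the divisor on $U$ extends to a Cartier divisor $D_1$. We may assume that $Y'$ dominates $Y_1$. Then $N=L-D_1$ is nef over $Y_1$ and is zero over $U$.

Let $\LL$ be an algebraically closed valued field over $k$, of any rank, and let $P\in U(\LL)$ specialise to $z$. Each lift $P'\in Y'(\LL)$ of $P$ extends to the valuation ring. Let $N(P')$ be the value of a local equation of $N$ there. We claim that $N(P')$ does not depend on the lift.

After spreading out, this is a first-order statement about $\LL$ with parameters in $k$. By the theory of algebraically closed valued fields \cite{Rob56}, it suffices to take for $\LL$ the algebraic closure of $\bar k((t))$. The fibre over $P$ is connected, so two lifts are joined by a chain of curves. Over a finite extension of $\bar k[[t]]$, take regular models of the normalisations of these curves which map to $Y'$. On each model, $N$ is vertical and nef, hence a multiple of the special fibre by Zariski's lemma. The claim follows.

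Let $\xi$ be a point over $z$ of the inverse limit of the admissible blow-ups (cf.\ \cite{Tem11}), and write $I\cO_\xi=(\varpi)$. Every finitely generated ideal of $\cO_\xi$ containing a power of $\varpi$ is principal. Hence an element outside $\mathfrak n=\bigcap_j\varpi^j\cO_\xi$ divides a power of $\varpi$. It follows that $\cO_\xi[1/\varpi]=\cO_{U,x}$ for a point $x\in U$, and that $\cO_\xi/\mathfrak n$ is a valuation ring of $k(x)$.

By the claim, $N$ takes a single value on the points above $x$ in valued extensions of $k(x)$. Using a point over $\overline{k(x)}$, we see that $m$ times this value is the value of a unit $f\in\cO_{U,x}$, for some $m>0$. A Krull valuation $v$ of $K$ dominating $\cO_\xi$ gives such a point, over the residue field of $\cO_v[1/\varpi]$. So $m\,v(N)=v(f)$ for all such $v$.

Thus no valuation dominating $\cO_\xi$ is centred in $\Supp(mN-\dv f)$. The space of Krull valuations is compact in the constructible topology. So $mN=\dv f$ over a neighbourhood of the image of $\xi$ in some admissible blow-up. The inverse limit is quasi-compact, and each of its points specialises to a point over $z$. Hence finitely many of these neighbourhoods cover it, and we take $Y''$ dominating the corresponding blow-ups.
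\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flips}]
Fix a closed point $z\in f(\Exc f)$ and base change to $R=\cO_{Z,z}$. Let $I\subseteq R$ be the ideal of $f(\Exc f)$. Let $E_1,\dots,E_l$ be the components of $\lfloor\Delta\rfloor$ meeting $f^{-1}(z)$, so that $l\geq d-4$. Let $\fj\subseteq R$ be the sum of the ideals of the $f(E_i)$.

Fix a Cartier divisor $D=r_0(K_Y+\Delta)$ with $r_0\geq2$. It suffices to show that $\cR=\bigoplus H^0(Y,mD)u^m$ is finitely generated. Put $\Delta_-=\Delta-\eta\sum E_i$, with $\eta>0$ so small that $K_Y+\Delta_-\sim_\Q\mu D$ for some $0<\mu<1$. Write $A=A_{Y,\Delta}$ and $A_-=A_{Y,\Delta_-}$.

\smallskip
\emph{Step 1: the traces.} We use all the traces given by Example \ref{ex:trace} for $\Delta$ and for $\Delta_-$. Let
\[
o(w)=\inf\{w(G)\mid 0\le G\sim_\Q K_Y+\Delta\}.
\]
The divisors $D$, $K_Y+\Delta$ and $D-K_Y-\Delta$ are positive multiples of one another. So the supremum of $A_\Theta$ over the traces for $\Delta$ is $A+o$. In the same way, the supremum over the traces for $\Delta_-$ is at least $A_-$.

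We claim that there is $\delta>0$ such that
\begin{equation}\label{eq:slack}
o(w)\geq\delta\,w(I)\qquad\text{for all valuations $w$ on }R.
\end{equation}
It suffices to show that $o(w)>0$ for each of the finitely many Rees valuations $w$ of $I\cO_Y$. The centre of such a $w$ lies on a component $\Gamma$ of $\Exc f$. On a regular alteration of $Y$, choose a prime divisor $P$ mapping onto $\Gamma$. Let $\gamma$ be the curve class cut by ample divisors on the generic fibre of $P\to f(\Gamma)$. For $G$ as above we have $(G-\ord_P(G)P)\cdot\gamma\geq0$, while $G\cdot\gamma$ is a fixed negative number. So $\ord_P(G)$ is bounded below by a positive constant. Izumi's inequality at the centre of $w$ gives $o(w)>0$.

\smallskip
\emph{Step 2: a bound near the stratum.} Take $c$ as in Lemma \ref{lem:rate}. Replacing it by a multiple, we assume that over $R[1/c]$ the map $f$ is an isomorphism, $Y$ is regular, and $K_Y=\Delta=0$. We claim that there is $s>0$ such that, for valuations $w$ on $R$,
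\begin{equation}\label{eq:tube}
w(\fj)>s\,w(I)\quad\Longrightarrow\quad w(c)\le s\big(A_-(w)+w(I)\big).
\end{equation}

Otherwise there are valuations $w^{(s)}$, for $s=1,2,\dots$, with
\[
w^{(s)}(c)=1,\qquad A_-(w^{(s)})+w^{(s)}(I)<1/s,\qquad w^{(s)}(\fj)>s\,w^{(s)}(I).
\]
Let $w$ be their pointwise limit on $R$ along a nonprincipal ultrafilter. It is a semivaluation with $w(c)=1$ and $w(I)=0$. The numbers $\ell(w^{(s)})$ are bounded above, so (b) for $R[1/c]$ shows that $w$ is a valuation. The function $\ell$ is lower semicontinuous. The function $w\mapsto w(K_Y+\Delta_-)$ is continuous, since $-(K_Y+\Delta_-)$ is ample. Hence $A_-(w)\le0$.

Let $\fp$ be the centre of $w$ in $R$. If $I^N\subseteq\fp+\fj$ for some $N$, then
\[
N\,w^{(s)}(I)\geq\min\{w^{(s)}(\fp),\,w^{(s)}(\fj)\}
\]
for all $s$. This is impossible, because $w(\fp)>0=w(I)$ and $w^{(s)}(\fj)>s\,w^{(s)}(I)$. So there is a prime $\fq\supseteq\fp+\fj$ not containing $I$. It is a non-closed point of $Y$ lying on all the $E_i$, of codimension at most $d-1\le l+3$. As $w$ is a valuation on $\cO_{Y,\fq}$, this contradicts Lemma \ref{lem:inversion}.

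\smallskip
\emph{Step 3: finitely many asymptotic orders.} Fix $s'>s(d+2)/\delta$. Let $\cG_i^\lambda\subseteq\cR$ consist of the sections vanishing to order at least $\lambda/s'$ along $E_i$. Let $\cG$ be the join of the $\cG_i$; if $l=0$, take $\cG^\lambda=0$ for $\lambda>0$. By \eqref{eq:trace}, $\cG$ has loss $0$ for the traces attached to $\Delta$, because each $E_i$ has coefficient one. It has loss $ls'$ for those attached to $\Delta_-$.

Let $(w,\beta)$ be as in the assumption of Proposition \ref{prop:finite}. By Step 1,
\[
w(I)\le(d+2)/\delta,\qquad A_-(w)\le ls'+d+2 .
\]
Moreover $w(\fj)\geq s'>s\,w(I)$. So \eqref{eq:tube} bounds $w(c)$, and Proposition \ref{prop:finite} gives a finite set $\Sigma$.

Write $E_i=\mu_iD+\dv h_i$ with $\mu_i\in\Q$ and $h_i\in K^*\otimes\Q$. Add $h_i^{1/\mu_i}$ to $\Sigma$ whenever $\mu_i\neq0$. We claim that $\sigma(v)\in v(\Sigma)$ for every valuation $v$ centred at $z$.

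If $\dv\varphi+\mu D\geq0$ with $\varphi\in K^*\otimes\Q$ and $\mu\in\Q$, then $v(\varphi)\geq\mu\sigma(v)$. For $\mu\geq0$ this follows from the definition of $\sigma$. For $\mu<0$, multiply a power of $\varphi$ by sections of the opposite multiple of $D$ to land in $R$. In particular $\gamma_i:=v(h_i)-\mu_i\sigma(v)\geq0$. If $\varphi\in\cR_m$ vanishes to order $a$ along $E_i$, the same observation for $\varphi/h_i^a$ gives $v_0(\varphi u^m)\geq a\gamma_i$.

So if all the $\gamma_i$ are positive, a multiple of $v_0$ dominates $\cG$, and the claim holds. If $\mu_i=0$, then $\gamma_i>0$, because $E_i$ meets $f^{-1}(z)$. If $\mu_i\neq0$ and $\gamma_i=0$, then $\sigma(v)=v(h_i)/\mu_i$. This proves the claim.

\smallskip
\emph{Step 4: $\sigma$ descends to a model.} Replace $D$ by a multiple, and rescale $\cR$, $\sigma$ and $\Sigma$ accordingly, so that $\Sigma\subseteq K^*$. Add to $\Sigma$ an element $c^{-N}$ with $\cR_m\subseteq c^{-Nm}R$ for all $m$. Let $Y'$ be a normal projective model over $R$ at each point of which $\Sigma$ is totally ordered by divisibility.

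Let $y\in Y'$ be a closed point. Take the most divisible $b\in\Sigma$ such that $\cR_m\subseteq b^m\cO_{Y',y}$ for all $m$. Suppose that $\sigma(v)>v(b)$ for all divisorial $v$ centred at $y$. By Step 3, all these $v$ satisfy $\sigma(v)\geq v(b')$, where $b'$ is the next strictly more divisible element of $\Sigma$. Their valuation rings intersect in $\cO_{Y',y}$, so $\cR_m\subseteq b'^m\cO_{Y',y}$. This contradicts the choice of $b$.

Hence $\sigma(v)=v(b)$ for one divisorial $v$ centred at $y$. By Izumi's inequality, the same holds for all divisorial valuations on $\cO_{Y',y}$. So $L=-\sum_P\sigma(\ord_P)P$ is a Cartier divisor on $Y'$, with local equation $b^{-1}$ at $y$. It is nef by Lemma \ref{lem:curve}, applied over $\bar k$. It agrees with $D$ away from $V(I)$. Since $f$ is small, $H^0(Y',mL)=\cR_m$.

\smallskip
\emph{Step 5: conclusion.} By Lemma \ref{lem:descent}, after replacing $D$ by a multiple once more, we may assume that $Y'$ is the normalised blow-up of an ideal containing a power of $I$. Write $\cO(-F)$ for the inverse image of this ideal. By Step 1 we have $\sup A_\Theta(v)\geq2\epsilon\,v(F)$ for some $\epsilon>0$, the supremum being over the traces for $\Delta$.

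These traces are defined by sections of multiples of the nef divisor $L$. By Fujita vanishing, finitely many of them already satisfy $\max A_\Theta(v)\geq\epsilon\,v(F)$. By Theorem \ref{thm:semiample}, $L$ is semiample. So $\cR$ is finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $f\colon Y\to Z$ be the small contraction of a ray. We recall the argument of \cite[Lemma 3.1]{HW22a}. Since $-F$ is ample, some $\pi$-exceptional prime divisor $E$ is negative on the ray. The pullback of a relatively ample divisor on $Z$ is numerically equivalent over $X$ to $-\sum b_iE_i$, where the $E_i$ are the $\pi$-exceptional prime divisors. All the $b_i$ are positive by the negativity lemma. This sum is zero on the ray, so some $\pi$-exceptional prime divisor $E'$ is positive on it.

Thus every flipping curve meets $E\cap E'$. For $d\le6$, Theorem \ref{thm:flips} applies. Flips and divisorial contractions preserve the hypotheses of Theorem \ref{thm:main}, by the usual arguments \cite[3.36, 3.37, 3.44]{KM98}. So the program can be continued.
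\end{proof}

\subsection{Termination}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
We have just seen that every flipping locus meets a stratum of codimension two. The proof of special termination \cite[Theorem 4.2.1]{Fuj07}, carried out on the normalisations of the strata, shows that all but finitely many flipping loci avoid the strata of dimension at most two. This uses only the MMP for surfaces, and it settles the case $d\le4$ (cf.\ \cite{HW23}). From now on $d=5$.

\smallskip
\emph{Step 1: the program.} Following \cite{Kol21}, choose an exceptional $\R$-divisor $H$, ample over $X$, whose coefficients are linearly independent over $\Q$. Run the MMP $Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots$ with scaling of $H$, and put $D_t=K_Y+\Delta+tH$. The exceptional divisors span $N^1(Y_i/X)$. By the independence of the coefficients, a single ray is therefore trivial at each positive threshold. So the scaling numbers $t_1>t_2>\cdots$ decrease strictly, and $Y_i$ is the ample model of all classes near $D_t$ for $t\in(t_{i+1},t_i)$.

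Suppose that the program is infinite and that $t_\infty=\lim t_i>0$. Discrepancies increase strictly over the locus where a step is not an isomorphism. So the strata of $Y_i$ are strict transforms of strata of $Y$. Hence there is a three-dimensional stratum $V\subseteq Y$ such that every step is an isomorphism at its generic point, and its strict transform meets infinitely many flipping loci. We restrict to an affine open subset of $X$ over which this remains true.

Choose ample exceptional Cartier divisors $H_1,\dots,H_\varrho$ which form a basis of the space of exceptional $\Q$-divisors on the original $Y$, and such that $H=\sum h_jH_j$ with all $h_j>0$. Fix a rational $\eta>0$ with $\eta<t_\infty h_j$ for all $j$, and a Cartier divisor
\[
D=r_0\Big(K_Y+\Delta+\eta\sum H_j\Big).
\]
Choose $\omega$ as in (c) for $V$, and move the $H_j$ off $V$ by linear equivalence. For $\mathbf x\in\R^\varrho$ write $\mathbf xH=\sum x_jH_j$. With variables $y_1,\dots,y_\varrho$, put
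\[
\cR_m=\bigoplus_{\mathbf x\in\mathbb N^\varrho}H^0(Y,mD+\mathbf xH)|_V\;y^{\mathbf x}\subseteq k(V)(y_1,\dots,y_\varrho).
\]
Then $\cR_0$ is a finitely generated domain, and $\cR$ is an algebra of the kind considered in Proposition \ref{prop:finite}.

\smallskip
\emph{Step 2: traces on $\cR$.} Obtain $\Delta_1$ from $\Delta$ by slightly lowering the coefficients of the components of $\lfloor\Delta\rfloor$ which do not contain $V$, so that $P=\Delta-\Delta_1+\frac\eta2\sum H_j$ is ample. We may assume that $\eta<1$. We have
\[
D-\tfrac\eta2\sum H_j-K_Y-\Delta_1=(1-1/r_0)D+P .
\]
For divisible $r$, let $g$ be the product of three nonzero factors: a $y$-homogeneous element of $\cR_{r(1-1/r_0)}$, an element of $H^0(Y,rP)|_V$, and $(y_1\cdots y_\varrho)^{-r\eta/2}$. After multiplying $g^{\lfloor q/r\rfloor}$ by one of finitely many homogeneous elements, we get a nonzero
\[
g_e\in H^0\big(Y,qD+\mathbf xH-(q-1)(K_Y+\Delta_1)\big)\big|_V\;y^{\mathbf x}\qquad\text{with all }x_j>-q .
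\]
Use the residue of $\omega$ wedged with the $\dlog y_j$. By \eqref{eq:trace} on $Y$ and (c), the $g_e$ define a trace on $\cR$. The condition $x_j>-q$ ensures that no negative powers of $y$ occur in its image.

Let $\mathcal N=\Spec_{V^\nu}\bigoplus_{\mathbf x\in\mathbb N^\varrho}\cO(\mathbf xH)$, with coordinate divisors $N_j$. It is proper over $\Spec\cR_0$. For a valuation $w$ on $\cR_0$ we have $w(N_j)=w(y_j)-w(H_j)$ and $\sigma(w)\geq-w(D)$, where divisors are restricted to $V$. Therefore
\begin{align*}
\sup_\Theta A_\Theta(w)&=\ell(w)+\sigma(w)/r_0+w(P)+\tfrac\eta2\sum w(y_j)\\
&\geq\ell(w)-w(K_Y+\Delta_1)+\tfrac\eta2\sum w(N_j).
\end{align*}
The last expression is the log discrepancy of $w$ for $\big(\mathcal N,(\Delta_1)_V+(1-\frac\eta2)\sum N_j\big)$. As $\dim V=3$, this pair has a log resolution, and it is klt by Lemma \ref{lem:strata}. By Lemma \ref{lem:density}, its log discrepancy is at least $\epsilon\,w(c)$ for some $\epsilon>0$, where $c$ is as in Lemma \ref{lem:rate}. So Proposition \ref{prop:finite} applies, with $\cG^\lambda=0$ for $\lambda>0$, and gives a finite set $\Sigma$.

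\smallskip
\emph{Step 3: finitely many walls.} Let $v$ be a divisorial valuation centred on $V$. Let $o_v(\mathbf x)\in[0,\infty]$ be its asymptotic order of vanishing on the restrictions to $V$ of the linear systems $|m(D+\mathbf xH)|$. This function is convex and nonincreasing in each variable. We extend it by continuity to the real points in the interior of the region where it is finite.

For $\mathbf s\in\R^\varrho_{\geq0}$, let $v^{\mathbf s}$ be the Gauss extension of $v$ with $v^{\mathbf s}(y_j)=s_j+v(H_j)$. Then
\[
\sigma(v^{\mathbf s})+v(D)=\inf_{\mathbf x\in\Q^\varrho_{\geq0}}\big(o_v(\mathbf x)+\mathbf s\cdot\mathbf x\big).
\]
For $b\in\Sigma$, the function $\mathbf s\mapsto v^{\mathbf s}(b)$ is piecewise affine. Its gradients lie in a finite set $\mathcal T\subseteq\Q^\varrho$ which does not depend on $v$. So the concave function above is a minimum of finitely many affine functions with gradients in $\mathcal T$.

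By Legendre duality, the closed epigraph of $o_v$ is the sum of the positive orthant and the convex hull of finitely many points lying over $\mathcal T$. Hence there are finitely many rational hyperplanes, independent of $v$, off which $o_v$ is locally affine in the interior of its domain. The line $\mathbf x(t)=r_0(th_j-\eta)_j$ corresponds to $r_0D_t$. It lies in no rational hyperplane, and for $t>t_\infty$ it lies in the interior of the domain. So all the functions $t\mapsto o_v(\mathbf x(t))$ are locally affine on $(t_\infty,\infty)$ outside one finite set.

On the other hand, consider a flip $Y_{i-1}\dashrightarrow Y_i$ whose flipping locus meets the strict transform of $V$. On the normalised graph, the pullbacks of $D_t$ from the two sides differ by $(t_i-t)N$. Here $N\geq0$ is $\R$-Cartier, and by the negativity lemma its support is the whole preimage of the flipping locus. The strict transform of $V$ meets $\Supp N$ and is not contained in it. So $v(N|_V)>0$ for some $v$, and for this $v$ the slope of $o_v(\mathbf x(t))$ changes at $t_i$. This happens for infinitely many $i$, a contradiction. Thus the program terminates or $t_i\to0$.

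\smallskip
\emph{Step 4: conclusion.} Write $K_Y+\Delta=\pi^*(K_X+\pi_*\Delta)+G$. The coefficients of $G$ are the log discrepancies of the exceptional divisors for $(X,\pi_*\Delta)$. Use the subscript $i$ for strict transforms on $Y_i$. As $G_i+t_iH_{Y_i}$ is nef and exceptional over $X$, the negativity lemma gives
\begin{equation}\label{eq:negativity}
G_i\le-t_iH_{Y_i}.
\end{equation}
Suppose that $(X,\pi_*\Delta)$ is log canonical, so that $G\geq0$. If $t_i\to0$, then \eqref{eq:negativity} forces $G_i=0$ for $i\gg0$. Then $Y_i$ has no negative ray, which is absurd. So the program terminates.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Corollary \ref{cor:pl}]
In both cases every flipping curve lies in a component of the reduced boundary. Apply Theorem \ref{thm:flips} with $d=5$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:factor}]
Run the program of Theorem \ref{thm:main}(3), and let $G$ be as in the last step of its proof. We get $G_i\le0$ for some $i$. This follows from the negativity lemma if the program terminates, and from \eqref{eq:negativity} otherwise. It proves the first assertion.

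If $(X,\pi_*\Delta)$ is klt, then $Y_i\to X$ has no exceptional divisor. Since $X$ is $\Q$-factorial, it is an isomorphism.
\end{proof}

\end{document}
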